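\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{On sketching and $L^1$-distortion of lamplighter metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\big\lVert#1\big\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\com}{{\sf com}}
\newcommand{\sk}{{\sf sk}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\begin{document}

\begin{abstract}
Suppose that two players each hold a configuration of lamps on the $n\times n$ grid. For $D$ larger than an absolute constant, the number of bits they must exchange to estimate the distance between their configurations in $\Z_2\wr\Z^2$ within a factor $D$ has exact order
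$$
1+\frac{\log n}{D}.
$$
In particular, the planar lamplighter is not sketchable. Also, the $L^1$-distortion of $\Z_2\wr\Z_n^m$ has order $m\log n$, uniformly in $m,n\geq 2$. This answers two questions of Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald.
\end{abstract}

\maketitle

In this note, we determine how much communication is needed to estimate the length of a travelling salesman tour through the symmetric difference of two planar sets. This length is, up to constants, the word metric on the zero section of the lamplighter group $\Z_2\wr \Z^2$. Our motivation is the following problem of G. Antonelli, E. Caputo, N. Cavallucci, L. Nalon, A. Naor and P. Wald (Question 1.8 of \cite{ACCNNW}).

\begin{quest}\label{quest}
Is the zero section of $\Z_2\wr\Z^2$ sketchable?
\end{quest}

To explain the terms, let $G$ be $\Z^m$ or $\Z_n^m$ with its standard generators. The {\em zero section} of $\Z_2\wr G$ is the group of finite subsets of $G$ under symmetric difference, which we write additively. The word metric restricts on it to $d(A,B)=\norm{A+B}$, where
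$$
\norm K=|K|+\min\{\text{length of a closed walk from $0$ visiting all of $K$}\}.
$$
Given $r>0$ and $D\geq 1$, call a pair $A,B$ {\em near} if $d(A,B)\leq r$ and {\em far} if $d(A,B)>Dr$. In a {\em protocol}, two players, who hold $A$ and $B$ respectively and share a random seed, exchange bits. The seed and the transcript determine an answer, which must be correct with probability at least $\frac23$ on every near pair and every far pair. A {\em sketch} of size $s$ is a protocol in which each player sends a single message of $s$ bits, depending only on the seed and on that player's input. A metric space is {\em sketchable} if, for some fixed $s$ and $D$, there is such a sketch for every $r$.

For $n\geq 2$, restrict the inputs to subsets of $\{1,\ldots,n\}^2\subseteq\Z^2$. We let $\com(n,D)$ be the least $s$ so that, for every $r$, there is a protocol exchanging at most $s$ bits, and define $\sk(n,D)$ likewise for sketches. Thus $\com(n,D)\leq 2\,\sk(n,D)$.

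F. Baudier, P. Motakis, Th. Schlumprecht and A. Zs\'ak showed that $\Z_2\wr\Z_n^m$ embeds into $L^1$ with distortion $O(m\log n)$ (Corollary 8 of \cite{BMSZ}). By \cite{KOR}, this gives sketches of constant size when $D$ has order $\log n$. At the other end, the spanning tree algorithm of G. Frahling, P. Indyk and C. Sohler \cite{FIS} achieves constant approximation in polylogarithmic space. The main result of \cite{ACCNNW}, which builds on work of C. Gartland and M. Ostrovskii and solves a problem of Naor and Y. Peres \cite{NP}, is that $\Z_2\wr\Z_n^2$ requires distortion of order $\log n$ to embed into a space of negative type. The inequality proved there averages over distances of many different magnitudes, whereas a sketch only has to work at a single threshold, so it leaves Question \ref{quest} open.

Theorem \ref{main} below gives a negative answer, together with the optimal tradeoff between communication and approximation. Theorem \ref{dimension} settles a second question of \cite{ACCNNW}, on the dependence of the distortion on $m$. Both lower bounds start by averaging a Hilbert space valued map over all translations, as in \cite{AMM}. Namely, let $V$ be a finite set and let $F$ map the subsets of $V$ into a Hilbert space, with Walsh expansion $F(w)=\sum_{S\subseteq V}(-1)^{|w\cap S|}\hat F(S)$. If $K\subseteq V$ and $w\subseteq V$, $z\subseteq K$ are independent uniformly random subsets, then Parseval's identity gives
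\begin{equation}\label{average}
\E\,\Norm{F(w+z)-F(w)}^2=2\sum_{S\cap K\neq\emptyset}\norm{\hat F(S)}^2.
\end{equation}
As in \cite{ACCNNW}, inequalities for $F$ thereby reduce to comparisons of hitting probabilities of random sets. Throughout, $\lesssim$, $\gtrsim$ and $\asymp$ hide only absolute constants.

\begin{thm}\label{main}
There is an absolute constant $D_0$ so that, for all $n\geq 2$ and $D\geq D_0$ and with $t=1+\frac{\log n}{D}$, we have
$$
\com(n,D)\asymp t\qquad\text{and}\qquad t\lesssim \sk(n,D)\lesssim t\log(2t).
$$
Moreover, the lower bounds hold for all $D\geq 1$.
\end{thm}

\begin{proof}
We begin with the lower bound. Taking $r<1/D$, we see that $\com(n,D)\geq 1$. Since also $\com(n,D)$ is nondecreasing in $n$, it suffices to show that $\com(n,D)\gtrsim L/D$ when $n=2^L$ and $L\geq 2^{20}D$. Let $V=\{1,\ldots,n\}^2$. For $0\leq k\leq L$, divide $V$ into $4^k$ square {\em blocks} of side $n2^{-k}$. We say that these have generation $k$ and write $g(Q)=k$.

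\medskip\noindent{\em Two random sets.}
Toss an independent fair coin for every block of positive generation. A block is {\em retained} if all blocks of positive generation containing it received heads. Let $X\subseteq V$ be the union of the retained blocks of generation $L$, that is, $X$ is a fractal percolation set. Also, with $a\in[0,1]$ and $b\in[0,n)$ independent and uniform, define the random line
$$
Y=\big\{(i,j)\in V : j\equiv\lfloor ai+b\rfloor \bmod n\big\}.
$$
We claim that, for every nonempty $S\subseteq V$,
\begin{equation}\label{hitting}
\Prob(X\cap S\neq\emptyset)\leq 148\cdot\Prob(Y\cap S\neq\emptyset).
\end{equation}
To prove this, we compare both sides with a capacity. The first comparison is a case of a theorem of R. Lyons \cite{lyons}, for which we give an induction in the manner of \cite{marchal}. The second is a discrete form of the energy estimate for projections \cite{kaufman,mattila} (see also \cite{PS}).

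For a block $Q$ meeting $S$, set
$$
\frac1{\kappa(Q)}=\min_\mu\sum_{R\subseteq Q}2^{g(R)-g(Q)}\mu(R)^2,
$$
where $R$ ranges over blocks and $\mu$ over probability measures on $S\cap Q$. Set $\kappa(Q)=0$ if $Q\cap S=\emptyset$. If $Q$ has children $Q_1,\ldots,Q_4$ and $u=\sum_i\kappa(Q_i)$, then optimising over the masses $\mu(Q_i)$ gives $\kappa(Q)=\frac u{2+u}$. Let $h(Q)$ be the probability that $X$ meets $S\cap Q$, given that $Q$ is retained. We show by induction that
$$
1-\tfrac12h(Q)\geq e^{-2\kappa(Q)}.
$$
This holds in generation $L$, where $h=\kappa\in\{0,1\}$. If it holds for the children of $Q$, then $1-h(Q)=\prod_i\big(1-\frac12h(Q_i)\big)\geq e^{-2u}$, and so
$$
1-\tfrac12h(Q)\geq e^{-u}\cosh u\geq \exp\Big(-u+\frac{u^2}{2+u}\Big)=e^{-2\kappa(Q)}.
$$
Here $\log\cosh u\geq \frac{u^2}{2+u}$ follows by integrating $\tanh u=1-\frac2{1+e^{2u}}\geq 1-\frac4{(2+u)^2}$. In particular, $\Prob(X\cap S\neq \emptyset)=h(V)\leq 4\kappa(V)$.

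Now let $\mu$ be a minimiser for $Q=V$. For every fixed $a$, each point of $V$ lies on $Y$ with probability $\frac1n$, so $\E[n\mu(Y)]=1$. Distinct points of the same column never both lie on $Y$. If $(i,j),(i',j')\in Y$ and $e=|i-i'|\geq1$, then the cyclic distance from $j$ to $j'$ is at most $e$ and $a(i'-i)$ is within distance $1$ of $j'-j+n\Z$. The latter has probability at most $\frac2e$, so the two points both lie on $Y$ with probability at most $\frac2{ne}$. Moreover, if $n2^{-k-1}<e\leq n2^{-k}$, they belong to blocks of generation $k$ that are equal or neighbours in the torus $\Z_n^2$. Each block has at most $8$ neighbours, whence
$$
\E\big[(n\mu(Y))^2\big]\leq 2^L\sum_{g(Q)=L}\mu(Q)^2+\sum_{k=0}^L4\cdot 2^k\cdot 9\sum_{g(Q)=k}\mu(Q)^2\leq \frac{37}{\kappa(V)}.
$$
By the Cauchy--Schwarz inequality, $\Prob(Y\cap S\neq\emptyset)\geq \kappa(V)/37$, which proves (\ref{hitting}).

\medskip\noindent{\em Their lengths.}
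The line $Y$ wraps around at most once, so visiting it column by column takes at most $6n$ steps. Thus $\norm z\leq 7n$ for all $z\subseteq Y$. In contrast, if $Z$ is a uniformly random subset of $X$, then
\begin{equation}\label{long}
\Prob\big(\norm Z\geq 2^{-15}nL\big)\geq 2^{-24}.
\end{equation}
Indeed, for each block $Q$ of even generation $k\leq L-2$, fix one of its four central grandchildren $Q^*$. Let $E_Q$ be the event that $Q^*$ is the only retained grandchild of $Q$ and that $Z$ meets $Q^*$. A retained block misses $X$ with conditional probability at most $\frac12$, by induction and because $(\frac34)^4\leq\frac12$. Therefore, $\Prob(E_Q)\geq 2^{-k}\cdot2^{-8}\cdot\frac14$. The rings $Q\setminus Q^*$ for which $E_Q$ occurs are pairwise disjoint, and a walk from $0$ visiting $Z$ passes through at least $n2^{-g(Q)-2}$ points of each. Hence
$$
\norm Z\geq W:=\sum_Qn2^{-g(Q)-2}\,1_{E_Q}\qquad\text{and}\qquad \E W\geq 2^{-12}n\lfloor L/2\rfloor.
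$$
The numbers $N_k$ of retained blocks of generation $k$ form a branching process with offspring mean $2$ and variance $1$, so $\E[(2^{-k}N_k)^2]\leq\frac32$. It follows that $(\E W^2)^{1/2}\leq \frac n2\lfloor L/2\rfloor$, and the Paley--Zygmund inequality gives (\ref{long}).

\medskip\noindent{\em From protocols to Hilbert space.}
We next add up independent near pairs, as was done for norms in \cite{AKR}, and apply the information theoretic direct sum argument of \cite{BJKS,AJP}. Put $M=\lfloor 2^{-20}L/D\rfloor\geq 1$ and $r=7nM$, so that $(D+1)r<2^{-15}nL$. Fix a protocol for this $r$ exchanging at most $s$ bits.

Let $Y_1,\ldots,Y_M$ be independent copies of $Y$. Given these, let $a_i,b_i\subseteq Y_i$ and $w\subseteq V$ be independent uniformly random subsets. Write $\omega$ for the seed together with $Y_2,\ldots,Y_M$. For $u,v\subseteq V$, let $P^\omega_{u,v}$ be the distribution, given $\omega$, of the transcript on the inputs
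$$
u+a_2+\cdots+a_M\qquad\text{and}\qquad v+b_2+\cdots+b_M.
$$
For a fixed seed, the inputs producing a given transcript $\tau$ form a product set. So $P^\omega_{u,v}(\tau)$ is a function of $u$ times a function of $v$, and hence
\begin{equation}\label{paste}
P^\omega_{u,u}(\tau)P^\omega_{v,v}(\tau)=P^\omega_{u,v}(\tau)P^\omega_{v,u}(\tau).
\end{equation}
View $F(u,v)\colon(\omega,\tau)\mapsto P^\omega_{u,v}(\tau)^{1/2}$ as a unit vector in the $L^2$-space of the law of $\omega$ times counting measure, and set $F(u)=F(u,u)$.

Let $\Pi$ be the transcript on the inputs $w+\sum_{i=1}^Ma_i$ and $w+\sum_{i=1}^Mb_i$. Given $\omega$, $w$ and $Y_1$, the pairs $(a_i,b_i)$ are independent. The sum of their conditional mutual informations with $\Pi$ is thus at most the conditional entropy of $\Pi$, which is at most $s$. By symmetry, the term for $i=1$ is at most $s/M$. This term is the expected relative entropy of $P^\omega_{w+a_1,w+b_1}$ with respect to its average $\bar P$ over $a_1,b_1$. As the relative entropy of $P$ with respect to $P'$ dominates $\sum_\tau(\sqrt{P(\tau)}-\sqrt{P'(\tau)})^2$, we obtain
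$$
\E\,\Norm{F(w+a_1,w+b_1)-\bar P^{1/2}}^2\leq \frac sM.
$$
The same holds with $a_1$ and $b_1$ interchanged, so (\ref{paste}) gives
\begin{equation}\label{near}
\begin{split}
&\E\,\Norm{F(w+a_1)-F(w+b_1)}^2\\
&\qquad=\E\,\Norm{F(w+a_1,w+b_1)-F(w+b_1,w+a_1)}^2\leq \frac{4s}M.
\end{split}
\end{equation}

On the other hand, suppose that $\norm{u+v}>(D+1)r$. Then the inputs defining $P^\omega_{u,u}$ and $P^\omega_{v,v}$ are always near, while those defining $P^\omega_{u,v}$ and $P^\omega_{v,u}$ are always far. Split the inner product according to the answer determined by $(\omega,\tau)$. By (\ref{paste}) and Cauchy--Schwarz,
$$
\langle F(u),F(v)\rangle=\int_{\text{``far''}}F(u,u)F(v,v)+\int_{\text{``near''}}F(u,v)F(v,u)\leq \frac13+\frac13,
$$
that is, $\norm{F(u)-F(v)}^2\geq \frac23$. Note that $a_1+b_1$ is a uniformly random subset of $Y_1$, independent of $w+a_1$. Taking $Z$ independent of $w$ and combining (\ref{average}), (\ref{hitting}), (\ref{long}) and (\ref{near}), we find that
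$$
\tfrac23\cdot 2^{-24}\leq \E\,\Norm{F(w+Z)-F(w)}^2\leq 148\cdot\frac{4s}M.
$$
Thus $s\gtrsim M\gtrsim L/D$, which proves the lower bounds.

\medskip\noindent{\em Sampling for the upper bounds.}
Now let $n\geq2$ and $r>0$ be arbitrary. Put $V=\{1,\ldots,n\}^2$, $\rho=\min\{r,n\}$ and $K=A+B$, where $A,B\subseteq V$ are the inputs. The {\em width} of a planar set is that of the thinnest strip containing it. For a dyadic square $Q\subseteq\R^2$ of side $\ell(Q)$, let $3Q$ be the concentric square of triple side and let $\beta(Q)$ be the width of $K\cap 3Q$ divided by $\ell(Q)$. The travelling salesman theorem of P. Jones \cite{jones}, whose relevance to lamplighters was observed in \cite{NP}, states that the least length of a connected set containing $K$ is
$$
\asymp\;{\rm diam}(K)+\sum_Q\beta(Q)^2\ell(Q).
$$

Let $\mathcal Q$ consist of the dyadic squares with $\frac12\leq \ell(Q)\leq\rho$ and $3Q\cap V\neq \emptyset$. Smaller squares have $\beta(Q)=0$. If $K\subseteq[1,\rho]^2$, then larger squares contribute $O(\rho)$ to the sum, and $\norm K$ is at most a constant times the sum of $\rho$ and the above least length. So, for $D$ sufficiently large,
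\begin{itemize}
\item[--] for a near pair, $K\subseteq [1,\rho]^2$ and $\sum_{Q\in\mathcal Q}\beta(Q)^2\ell(Q)\lesssim r$,
\item[--] for a far pair, $K\not\subseteq[1,\rho]^2$ or $\sum_{Q\in\mathcal Q}\beta(Q)^2\ell(Q)\gtrsim Dr$.
\end{itemize}

An {\em item} of level $j\geq0$ is a pair $(Q,j)$ with $Q\in \mathcal Q$. It is {\em bent} if $\beta(Q)\geq 2^{-j}$ and {\em straight} if $\beta(Q)<2^{-j-2}$. Its {\em cells} are the squares of side $2^{-j-5}\ell(Q)$ partitioning $3Q$, which we index by their {\em positions} in $\{1,\ldots,96\cdot2^j\}^2$. A cell is {\em occupied} if it meets $K$, and an item is occupied if one of its cells is. Call three positions {\em wide} if they form a set of width at least $10$. Replacing points by the centres of their cells changes the width by at most two cell sides. Therefore, the occupied positions of a straight item contain no wide triple, while those of a bent item have width at least $30$.

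Any set $P$ of positions of width at least $30$ contains a wide triple, which can be found as follows. Take a leftmost and a rightmost point of $P$, or a lowest and a highest, according to whether $P$ has greater horizontal or vertical extent. Add a point of $P$ at distance at least $15$ from the line through these two. No side of the resulting triangle exceeds $\sqrt2$ times its base, so its width is at least $15/\sqrt2>10$.

Using the seed, the players sample the items $(Q,j)$ independently with probabilities
$$
\frac{C_0\,4^{-j}\ell(Q)}{Dr},
$$
where $C_0\leq D_0$ is an absolute constant. Almost surely, only finitely many are sampled. Since $\beta(Q)\leq3$, the sum of $4^{-j}$ over the levels at which $Q$ is bent is $\gtrsim\beta(Q)^2$, while the sum over the levels at which it is not straight is $\lesssim\beta(Q)^2$. We first choose $C_0$ so that, for a far pair with $K\subseteq[1,\rho]^2$, a bent item is sampled with probability at least $0.99$. We then choose $D_0$ so that, for a near pair and $D\geq D_0$, all sampled items are straight with probability at least $0.99$.

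For a near pair, $K$ lies on a curve of length at most $r$ and so meets $O(r/\ell)$ squares of any grid of mesh $\ell\leq r$. Sum this over the $O(\log n)$ side lengths occurring in $\mathcal Q$. If $I_j$ is the number of occupied sampled items of level $j$ and $I_j'$ is the total number of their occupied cells, we get
\begin{equation}\label{sparse}
\E I_j\leq C_14^{-j}t\qquad\text{and}\qquad \E I'_j\leq C_12^{-j}t
\end{equation}
for an absolute constant $C_1\geq1$. Let $J$ be least with $4^J\geq 100C_1t$. Let $S_0$ consist of the points of $V$ lying outside $[1,\rho]^2$ or in $3Q$ for some sampled item $(Q,j)$ with $j>J$. Then
\begin{itemize}
\item[(a)] for a near pair, with probability at least $0.98$, all sampled items are straight and $K\cap S_0=\emptyset$,
\item[(b)] for a far pair, with probability at least $0.99$, either $K\cap S_0\neq\emptyset$ or some sampled item of level at most $J$ is bent.
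\end{itemize}

\medskip\noindent{\em The protocol.}
The players can {\em query} whether $K$ meets a given set $S\subseteq V$ by comparing the parities of $|A\cap S'|$ and $|B\cap S'|$ for $k$ independent uniformly random $S'\subseteq S$. This costs $2k$ bits. A positive reply is always correct, and an intersection is missed with probability $2^{-k}$.

Let $H$ be an integer with $2^H\geq 200C_1^2t$. For each $j\leq J$, take $\lceil4^{-j}t\rceil$ complete binary trees of height $H$ and assign the sampled items of level $j$ to independent uniformly random leaves of this forest. For a node $v$ of depth $h$, let $P_v$ be the set of positions occupied in at least one item assigned to a leaf below $v$. Whether $P_v$ meets a given set of positions is a query. To {\em examine} $v$, the players look for a wide triple in $P_v$ as described above, using five binary searches, and then query each of the three positions found. They {\em flag} $v$ if the triple is wide and all three replies are positive. This takes $O(j+1)$ queries. With a suitable $k=O(j+h+1)$, all replies are correct with probability at least $1-2^{-h}/200$.

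The players query $S_0$ with $k=10$ and then examine all roots and, recursively, all children of flagged nodes. They answer ``far'' if $K$ is found to meet $S_0$, if a leaf is flagged, or if they are about to exceed $C_2t$ bits, with $C_2$ chosen below. Otherwise, they answer ``near''.

If a sampled item of level at most $J$ is bent, then $P_v$ has width at least $30$ at every node on the branch to its leaf. All of these nodes are then flagged with probability at least $0.99$, unless the players have already answered ``far''. So, by (b), far pairs are recognised with probability at least $0.98$.

Consider instead a near pair. On the event in (a), every flagged node is {\em crowded}, meaning that at least two occupied items are assigned to leaves below it. As $I_j$ is a sum of independent indicators, $\E[I_j(I_j-1)]\leq(\E I_j)^2$. By (\ref{sparse}), the expected number of crowded nodes of level $j$ and depth $h$ is thus at most $C_1^24^{-j}2^{-h}t$. In particular, some leaf is crowded with probability at most $0.01$. Also, since $4^J\lesssim t$, the expected cost of examining all roots and all children of crowded nodes is
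$$
\lesssim\sum_{j,h\geq 0}(j+1)(j+h+2)4^{-j}2^{-h}\,t\lesssim t.
$$
For a large absolute $C_2$, this cost and that of the first query together exceed $C_2t$ with probability at most $0.01$. Near pairs are therefore recognised with probability at least $0.96$, and $\com(n,D)\lesssim t$.

\medskip\noindent{\em The sketch.}
Put $T=\lceil 200C_1t\rceil$ and give the sampled items independent uniform labels in $\{1,\ldots,100T^2\}$. For each level $j\leq J$, label and position, form the union of the cells in that position of the sampled items with that level and label. Record the parities of $K$ on ten independent uniformly random subsets of the part of $V$ in this union. This defines a random $\mathbb F_2$-linear map $\Phi$, where $\Phi(K)$ has $O(t^4)$ entries, each in $\mathbb F_2^{10}$.

Call a vector of this format {\em admissible} if it has at most $T$ nonzero entries and no three of them share a level and a label and have wide positions. There are at most $2^s$ admissible vectors, for some integer $s\lesssim t\log(2t)$. Let $\Psi$ be a uniformly random linear map into $\mathbb F_2^{s+10}$. The sketch of $A$ consists of $\Psi\Phi(A)$ and of the parities of $A$ on ten random subsets of $S_0$. The answer is ``near'' exactly when these ten parities agree for $A$ and $B$ and $\Psi\Phi(A)+\Psi\Phi(B)=\Psi\Phi(K)$ is the image of an admissible vector.

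For a near pair, (a) and (\ref{sparse}) show that, with probability at least $0.96$, the event in (a) occurs, $\sum_jI_j'\leq T$ and the occupied items have distinct labels. Then $\Phi(K)$ is admissible and the answer is correct. For a far pair, we use (b). An intersection with $S_0$ is missed with probability $2^{-10}$. A sampled bent item of level at most $J$ makes $\Phi(K)$ inadmissible with probability at least $1-3\cdot2^{-10}$, and an inadmissible vector has the same image as some admissible one with probability at most $2^{-10}$. Hence $\sk(n,D)\lesssim t\log (2t)$.
\end{proof}

For $m\geq2$, the zero section of $\Z_2\wr\Z^2$ sits isometrically in that of $\Z_2\wr\Z^m$. Letting $n\to\infty$ therefore answers Question \ref{quest}.

\begin{cor}
For $m\geq 2$, neither $\Z_2\wr\Z^m$ nor its zero section is sketchable.
\end{cor}

At the end of Section 1.1 of \cite{ACCNNW}, it is also asked whether the bound $O(m\log n)$ of \cite{BMSZ} is sharp in the dimension. The planar argument there compares Bernoulli sets with a random cross. We keep the Bernoulli sets, but use only a middle range of densities and replace the cross by the lines traced out by a random walk.

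\begin{thm}\label{dimension}
For all $m,n\geq 2$, the least distortion of an embedding of $\Z_2\wr\Z_n^m$, or of its zero section, into $L^1$ is $\asymp m\log n$.
\end{thm}

\begin{proof}
Only the lower bound for the zero section needs proof. Let $V=\Z_n^m$ and $N=n^m$. We may assume that $N\geq 2^{12}$. By a {\em line} we now mean a coset of one of the $m$ coordinate axes. Pick $y_0\in V$ uniformly at random. For $j=1,\ldots,m$, let $\lambda_j$ be a uniformly random line through $y_{j-1}$ and $y_j$ a uniformly random point of $\lambda_j$. Put $U=\lambda_1\cup\cdots\cup\lambda_m$. Going around the lines in order shows that $\norm z\leq 4mn$ for all $z\subseteq U$. We claim that every nonempty $S\subseteq V$ of density $\delta=|S|/N$ satisfies
\begin{equation}\label{walk}
\Prob(U\cap S\neq\emptyset)\gtrsim m\cdot\min\{\delta,N^{-1/2}\}^{1-1/m}.
\end{equation}

Passing to a subset of $S$, we may suppose that $\delta\leq N^{-1/2}$. By the Loomis--Whitney inequality \cite{LW}, the sizes of the $m$ projections of $S$ along the coordinate axes have product at least $|S|^{m-1}$. So at least a fraction $\delta^{1-1/m}$ of all lines meet $S$. Choose among these a family $\mathcal A$ making up a fraction $\alpha$ of all lines, where
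$$
\delta^{1-1/m}\leq\alpha\leq 2\delta^{1-1/m}\leq 2N^{-1/4}.
$$
Let $I$ be the number of $j$ with $\lambda_j\in\mathcal A$, so that $\E I=m\alpha$. Let $f(y)$ be the fraction of the lines through $y$ that belong to $\mathcal A$, and let $P$ be the transition operator of the walk $(y_j)$. Given $y_j$, the line $\lambda_j$ is uniform among the lines through $y_j$ and is independent of the later steps. Hence, with respect to the uniform probability measure on $V$,
$$
\Prob(\lambda_j,\lambda_{j+h}\in\mathcal A)=\langle f,P^{h-1}f\rangle\qquad(h\geq1).
$$

Since $0\leq f\leq 1$ and $f$ has mean $\alpha$, we have $\langle f,f\rangle\leq\alpha$ and every Fourier coefficient of $f$ has modulus at most $\alpha$. A character of $V$ involving exactly $k$ coordinates is an eigenvector of $P$ with eigenvalue $1-k/m$. Let $\epsilon=\frac1{100}$ and let ${\sf H}$ be the binary entropy function. The number of characters with $k\leq \epsilon m$ is at most $n^{\epsilon m}2^{{\sf H}(\epsilon)m}\leq N^{1/8}$. Therefore,
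$$
\langle f,P^{h-1}f\rangle\leq \alpha^2N^{1/8}+\alpha(1-\epsilon)^{h-1}.
$$
As $m\leq\log_2N$, it follows that
$$
\E I^2\leq m\alpha\Big(1+\frac2\epsilon+2mN^{-1/8}\Big)\lesssim m\alpha.
$$
So $\Prob(I>0)\geq(\E I)^2/\E I^2\gtrsim m\alpha$, which proves (\ref{walk}).

Let $\mathcal K$ be the set of powers of $2$ in $[N^{1/2},N^{2/3}]$, whereby $|\mathcal K|\gtrsim m\log n$. For $k\in\mathcal K$, let $B_k$ contain the points of $V$ independently with probability $k/N$. Then $B_k$ meets a set $S$ of density $\delta$ with probability at most $\min\{1,k\delta\}$. Summing geometric series over $k\leq1/\delta$ and over $k>1/\delta$ and using (\ref{walk}), we obtain
\begin{equation}\label{bernoulli}
\begin{split}
\sum_{k\in\mathcal K}k^{1/m-1}\,\Prob(B_k\cap S\neq\emptyset)
&\lesssim m\cdot\min\{\delta,N^{-1/2}\}^{1-1/m}\\
&\lesssim\Prob(U\cap S\neq\emptyset).
\end{split}
\end{equation}

Next, let $Z_k$ be a uniformly random subset of $B_k$. Put $a=(N/k)^{1/m}\geq 2^{1/3}$, $R=ma/200$ and $\theta=20/a$. The number of points in a ball of radius $R$ in $V$ is at most
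$$
e^{\theta R}\Big(\sum_{i\in\Z}e^{-\theta|i|}\Big)^m\leq e^{m/10}\Big(1+\frac a{10}\Big)^m\leq a^m=\frac Nk.
$$
Since $Z_k$ has density $\frac k{2N}$, the expected number of its points with no other point of $Z_k$ within distance $R$ is at least $k/4$. Hence
$$
\E\norm{Z_k}\geq R\,(k/4-1)\gtrsim mn\,k^{1-1/m}.
$$

Finally, suppose the zero section embeds into $L^1$ with distortion $\Delta$. The square root of the $L^1$-metric embeds isometrically into a Hilbert space \cite{schoenberg}, so there is a Hilbert space valued map $F$ with
$$
\norm{u+v}\leq\norm{F(u)-F(v)}^2\leq\Delta\norm{u+v}.
$$
Let $z$ be a uniformly random subset of $U$ and $w$ an independent uniformly random subset of $V$. By (\ref{average}) and (\ref{bernoulli}),
\[\begin{split}
mn\,|\mathcal K|&\lesssim\sum_{k\in\mathcal K}k^{1/m-1}\,\E\,\Norm{F(w+Z_k)-F(w)}^2\\
&\lesssim\E\,\Norm{F(w+z)-F(w)}^2\\
&\leq 4mn\Delta.
\end{split}\]
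Thus $\Delta\gtrsim|\mathcal K|\gtrsim m\log n$.
\end{proof}

While Theorem \ref{main} determines the order of $\com(n,D)$, it determines that of $\sk(n,D)$ only up to the factor $\log(2t)$, which is $O(\log\log n)$. The protocol avoids this factor by refining only the flagged nodes, which a single message cannot do. We do not know whether it is necessary for sketches.

\end{document}
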